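\documentclass{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
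\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Residual Representations of Semistable Jacobians]{A Local--Global Principle for Residual\\
Representations of Semistable Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a finite module for $G_\Q:=\Gal(\Qb/\Q)$. We show that $M$ occurs in the torsion of a semistable abelian variety over $\Q$ if and only if the same is true over $\Q_p$ for every prime $p$, and we make this local condition explicit. The abelian variety can be taken to be a Jacobian with open adelic Galois image, whose dimension depends only on the order of $M$.

In particular, every mod $\ell$ representation that is finite flat at $\ell$ and satisfies Grothendieck's unipotence condition at the other primes comes from a semistable Jacobian. We also deduce that every finite set of odd primes is the set of odd non-surjective primes of a semistable Jacobian.
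\end{abstract}
\maketitle

\section{Introduction}
Let $A/\Q$ be an abelian variety of dimension $g$ with a principal polarization. For each prime $\ell$, the group $G_\Q:=\Gal(\Qb/\Q)$ acts on $A[\ell]$ by similitudes of the Weil pairing, and the multiplier is the mod $\ell$ cyclotomic character $\chi$. We write
\[
\overline{\rho}_{A,\ell} \; \colon \; G_\Q \rightarrow \GSp_{2g}(\F_\ell)
\]
for this action. In the semistable case there is the following dichotomy.

\begin{thm}[Anni, Lemos and Siksek, {\cite{ALS}}]\label{thm:ALS}
Assume that $A$ is semistable, that $\ell \ge \max(5,g+2)$, and that some element of $G_\Q$ acts on $A[\ell]$ as a transvection. If $\overline{\rho}_{A,\ell}$ is irreducible then it is surjective.
\end{thm}

The remaining problem is therefore to understand the Jordan--H\"older factors of $A[\ell]$. Two local restrictions on them are classical. Write $I_p$ for an inertia group at $p$. Grothendieck \cite{SGA7} showed that $(\sigma-1)^2=0$ for $\sigma \in I_p$ when $p \ne \ell$, and Raynaud \cite{Raynaud74} restricted the characters of $I_\ell$ that can appear. For threefolds, these facts are combined in \cite{ALS} with Serre's modularity conjecture to eliminate the possible factors one at a time. This leads to a basic question: \emph{which Galois modules occur in the torsion of semistable abelian varieties over $\Q$, and is there any obstruction that is not local?}

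Several partial answers are known. By a theorem of Raynaud \cite[Th\'eor\`eme 3.1.1]{BBM}, a finite flat commutative group scheme over a local ring embeds in an abelian scheme, but this gives no variety over $\Q$. Any finite $G_\Q$-module embeds in a power of the Weil restriction of an elliptic curve, but Weil restriction along a ramified extension does not preserve semistability. The theorem of Khare and Wintenberger \cite{KW} places in a semistable Jacobian $J_0(N)$ the irreducible two-dimensional representations with determinant $\chi$ that are finite flat at $\ell\ge 5$ and unipotently ramified elsewhere. On the other hand, one cannot expect a given symplectic representation to be the whole of some $A[\ell]$. Counterexamples are due to Calegari \cite{Calegari} for elliptic curves, and to Chidambaram \cite{Chidambaram} in higher dimension.

We answer the question for all finite Galois modules. To state the local condition, let $M$ be a $G_\Q$-module of order $n$ and let $p$ be a prime. Choose $\pi \in \Qb_p$ with $\pi^n=p$, and for $\sigma \in G_{\Q_p}$ put $\kappa(\sigma)=\sigma(\pi)/\pi \in \mu_n$. A \emph{monodromy datum} consists of
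\begin{itemize}
\item a finite flat commutative group scheme $\cG$ of order $n$ over $\Z_p$;
\item a subgroup scheme $\cT \subseteq \cG$ of multiplicative type, and an \'etale quotient $\cY$ of $\cG/\cT$;
\item a Galois equivariant bilinear map $\nu \colon \cY(\Qb_p) \times \mu_n \rightarrow \cT(\Qb_p)$.
\end{itemize}
Writing $\overline{x}$ for the image of $x$ in $\cY$, we define a new action of $G_{\Q_p}$ on $\cG(\Qb_p)$ by
\begin{equation}\label{eqn:star}
\sigma * x=\sigma x+\nu(\sigma \overline{x},\kappa(\sigma)).
\end{equation}
We say that $M$ is \emph{log flat at $p$} if its restriction to $G_{\Q_p}$ has this form. The notion comes from work of Raynaud \cite{Raynaud94} and Kato \cite{Kato}, although we use no logarithmic geometry. Taking $\cT=\cY=0$, we see that a module which is finite flat at $p$ is log flat at $p$. For $p \nmid n$, the condition is exactly that of Grothendieck (Lemma~\ref{lem:tame}). Our main result is the following.

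\begin{thm}\label{thm:main}
For a finite $G_\Q$-module $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ is a subquotient of the torsion of a semistable abelian variety over $\Q$.
\item[(ii)] For every prime $p$, the restriction of $M$ to $G_{\Q_p}$ is a subquotient of the torsion of a semistable abelian variety over $\Q_p$.
\item[(iii)] $M$ is log flat at every prime.
\item[(iv)] $M$ embeds in a semistable Jacobian $J/\Q$ with $\End_{\Qb}(J)=\Z$.
\end{enumerate}
\end{thm}

No self-duality is required of $M$, and there is no condition at infinity. The substance of the theorem is that (iii) implies (iv). We prove this in a stronger form, where the dimension does not depend on the ramification of $M$, and where all the other constituents of $J[\ell]$ are determined for odd $\ell$.

\begin{thm}\label{thm:uniform}
Let $n \ge 1$, and let $S$ be a finite set of primes. There are arbitrarily large integers $g$ with the following property. For every $G_\Q$-module $M$ of order $n$ there exist a curve $C/\Q$ of genus $g$, with Jacobian $J$, and an embedding $M \subset J(\Qb)$ of $G_\Q$-modules, such that:
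\begin{enumerate}
\item[(a)] $C$ has semistable reduction at every prime where $M$ is log flat, and good reduction at every prime of $S$ where $M$ is finite flat;
\item[(b)] the image of $G_\Q$ in $\GSp_{2g}(\hat{\Z})$ is open, and so $\End_{\Qb}(J)=\Z$;
\item[(c)] for every odd prime $\ell$, the subspace $M[\ell] \subset J[\ell]$ is totally isotropic, and $G_\Q$ maps onto $\GSp(M[\ell]^\perp/M[\ell])$;
\item[(d)] for every prime $\ell \ge 5$, the image of $\overline{\rho}_{J,\ell}$ contains a transvection.
\end{enumerate}
\end{thm}

We note three consequences.

\begin{cor}\label{cor:modl}
Let $\ell$ be a prime and let $k \ge 1$. There is an integer $g=g(k,\ell)$ such that the following holds. Let $\overline{\rho} \colon G_\Q \rightarrow \GL_k(\F_\ell)$ be finite flat at $\ell$, and suppose $(\overline{\rho}(\sigma)-1)^2=0$ for all $\sigma \in I_p$ and all $p \ne \ell$. Then $\overline{\rho}$ is a subrepresentation of $J[\ell]$ for some semistable Jacobian $J/\Q$ of dimension $g$, with good reduction at $\ell$ and with $\End_{\Qb}(J)=\Z$.
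\end{cor}

\begin{cor}\label{cor:ladic}
Let $\rho \colon G_\Q \rightarrow \GL_k(\Z_\ell)$ be crystalline at $\ell$ with Hodge--Tate weights in $\{0,1\}$, the cyclotomic character having weight $1$. Suppose $(\rho(\sigma)-1)^2=0$ for all $\sigma \in I_p$ and all $p \ne \ell$. Then for every $t$, the reduction of $\rho$ modulo $\ell^t$ embeds in a semistable Jacobian over $\Q$.
\end{cor}

\begin{cor}\label{cor:exceptional}
Let $L$ be a finite set of odd primes. There is a semistable Jacobian $J/\Q$ such that $\overline{\rho}_{J,\ell}$ is reducible for $\ell \in L$, and surjective for all other odd primes $\ell$.
\end{cor}

These results have two limitations. First, $g$ is large compared with $n$. Thus we do not settle the uniformity question stated in \cite{ALS}, in which the dimension is fixed and $\ell$ grows. Secondly, $J$ may have bad reduction at primes where $M$ is unramified. This cannot be avoided: the module $\Z/\ell\Z$ is unramified everywhere, while by Fontaine's theorem \cite{Fontaine} there is no non-zero abelian scheme over $\Z$.

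\bigskip

The curves $C$ are complete intersections in the quotient of a projective space by the Cartier dual of $M$. This is the Godeaux--Serre construction \cite{Serre58}, which Raynaud \cite{Raynaud79} extended to finite flat group schemes over a local base. Two further steps are needed to make it semistable everywhere. In Section~\ref{sec:model} we construct a model of the quotient whose fibres have only nodes in codimension one, even at primes where $M$ is not finite flat. For this we use a toric degeneration of the kind introduced by Mumford \cite{Mumford72}. In Section~\ref{sec:bertini} we prove a Bertini theorem that cuts such a model down to a curve which is semistable at all primes at once. The theorems are deduced in Section~\ref{sec:proof}.

\section{The local condition}\label{sec:local}

In this section $M$ is a $G_{\Q_p}$-module of order $n$. Formula \eqref{eqn:star} is the twist of $\cG(\Qb_p)$ by the cocycle $\kappa$, where $\zeta \in \mu_n$ acts by $x \mapsto x+\nu(\overline{x},\zeta)$. It follows that if $M$ is log flat then so is its Cartier dual $M^\vee=\Hom(M,\mu_n)$. Indeed, a datum for $M^\vee$ is given by $\cG^\vee$, its subgroup $\cY^\vee$, its quotient $\cT^\vee$, and the contragredient action of $\mu_n$.

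\begin{lem}\label{lem:tame}
Suppose $p \nmid n$. Then $M$ is log flat if and only if $(\sigma-1)^2=0$ on $M$ for all $\sigma \in I_p$.
\end{lem}
\begin{proof}
If $M$ is log flat then $\cG$ is \'etale, and the identity is clear from \eqref{eqn:star}. Conversely, assume the identity. Every $\sigma \in I_p$ then satisfies $\sigma^n=1$ on $M$, so $I_p$ acts through its cyclic quotient $\kappa \colon I_p \rightarrow \mu_n$. Let $\sigma_0$ map to a generator, and put $T=(\sigma_0-1)M$ and $Y=M/T$. These are unramified $G_{\Q_p}$-modules, and $\nu(\overline{x},\kappa(\sigma))=\sigma x-x$, for $\sigma \in I_p$, defines a Galois equivariant bilinear map $Y \times \mu_n \rightarrow T$. Twist the action on $M$ as in \eqref{eqn:star}, using $-\nu$. The result is unramified, and hence is the generic fibre of an \'etale group scheme $\cG$. The closure of $T$ in $\cG$ is of multiplicative type, since its order is prime to $p$. This gives a datum for $M$.
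\end{proof}

The next lemma is a form of Raynaud's description \cite{Raynaud94} of the torsion of a semistable $1$-motive.

\begin{lem}\label{lem:necessary}
If $M$ is a subquotient of the torsion of a semistable abelian variety $B/\Q_p$, then $M$ is log flat.
\end{lem}
\begin{proof}
After replacing $B$ by an isogenous variety, we may suppose that $M$ is the kernel of an isogeny $B \rightarrow B^\prime$. We use Raynaud's uniformization, which is functorial (see \cite[Chapters II and III]{FC} or \cite{Raynaud94}). It gives
\[
B(\Qb_p)=E(\Qb_p)/u(Y).
\]
Here $E/\Z_p$ is an extension of an abelian scheme by a torus $T$, the group $Y$ is a lattice with unramified Galois action, and $u$ is an equivariant injection. We use primes for the objects attached to $B^\prime$. The isogeny induces an isogeny $\phi \colon E \rightarrow E^\prime$ with finite flat kernel, and inclusions of finite index $Y \subseteq Y^\prime$ and $X_*(T) \subseteq X_*(T^\prime)$. Then
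\[
M=\{(b,y) \in E(\Qb_p) \times Y^\prime \; : \; \phi(b)=u^\prime(y)\}\,/\,\{(u(y),y) \; : \; y \in Y\}.
\]
Over an unramified field $F$ that splits $T$ and $Y$, every point of $E(F)$ is uniquely the sum of an integral point and the value at $p$ of a cocharacter of $T$. Thus $u(y)=u_0(y)+\lambda(y)(p)$, with $u_0(y)$ integral and $\lambda(y) \in X_*(T)$. The maps $u_0$ and $\lambda$ are equivariant, and compatible with their analogues for $B^\prime$.

Define $\cG$ by the displayed formula for $M$, with $u_0$, $u_0^\prime$ in place of $u$, $u^\prime$. It is an extension of $\cY=Y^\prime/Y$ by $\Ker(\phi)$, and so is finite flat over $\Z_p$. Let $\cT=\Ker(T \rightarrow T^\prime)$. As $n$ kills $\cT$, we have $n\lambda^\prime(y) \in X_*(T)$ for all $y \in Y^\prime$. The map
\[
\cG(\Qb_p) \rightarrow M, \qquad (b,y) \mapsto \bigl(b+(n\lambda^\prime(y))(\pi),\, y\bigr)
\]
is an isomorphism of groups. It carries the action \eqref{eqn:star} to the action on $M$ if we set $\nu(y,\zeta)=(n\lambda^\prime(y))(\zeta)$.
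\end{proof}

\section{Models for Godeaux--Serre quotients}\label{sec:model}

Let $Z$ be a scheme of finite type and pure dimension $m$ over a field $k$. We call $Z$ \emph{nodal} at a point of $Z(\overline{k})$ if the completed local ring there is
\[
\overline{k}[[x_1,\dotsc,x_m]] \qquad \text{or} \qquad \overline{k}[[x_0,\dotsc,x_m]]/(x_0x_1).
\]
We say that a scheme is \emph{nodal} (respectively \emph{smooth}) \emph{in codimension one} if it has pure dimension and is nodal (respectively smooth) outside a closed subset of codimension at least $2$.

Let $G$ be a finite commutative group scheme of order $n$ over $\Q$, with coordinate ring $\Q[G]$. Put
\begin{equation}\label{eqn:X}
r=n+2, \qquad V=\Q[G]^{\oplus r}, \qquad P=\Proj \Sym V, \qquad X=P/G,
\end{equation}
where $G$ acts by translation. Both $P$ and $X$ have dimension $m=rn-1 \ge 2$. The aim of this section is to prove the following.

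\begin{prop}\label{prop:model}
There is an integer $d_0$, depending only on $n$, with the following property. A suitable basis of $(\Sym^{d_0} V)^G$ embeds $X$ in some $\PP^N_\Q$, in such a way that its closure $\cX \subseteq \PP^N_\Z$ satisfies:
\begin{enumerate}
\item[(i)] if $G$ is log flat at $p$ then $\cX_{\F_p}$ is nodal in codimension one;
\item[(ii)] if $G$ is finite flat at $p$ then $\cX_{\F_p}$ is smooth in codimension one.
\end{enumerate}
\end{prop}

We begin with an elementary lemma, which explains the choice of $r$.

\begin{lem}\label{lem:free}
Let $\cH$ be a finite commutative group scheme of order at most $r-2$ over an algebraically closed field $k$. Let $\cY$ be an \'etale quotient of $\cH$, and write $\cH_y$ for the fibre over $y \in \cY$. Then $\cH$ acts freely on
\[
\Pi=\prod_{y \in \cY} \Proj \Sym \bigl(k[\cH_y]^{\oplus r}\bigr)
\]
outside a closed subset of codimension at least $3$.
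\end{lem}
\begin{proof}
A point of $\Pi$ is a family of non-zero linear maps $\phi_y \colon k[\cH_y] \rightarrow k^r$, each given up to a scalar. Their sum is a map $k[\cH] \rightarrow k^r$, and this is injective outside a closed subset of codimension at least $r-\dim k[\cH]+1 \ge 3$. Consider a point where it is injective. Let $h$ be a point of its stabilizer, with values in a local $k$-algebra. Translation by $h$ permutes the fibres $\cH_y$. The images of the $\phi_y$ are distinct, so $h$ lies in $\cH_0$. As $\phi_0$ is injective, $h$ acts on the functions on $\cH_0$ by a scalar. The scalar is $1$ because constant functions are fixed. Thus $h=0$.
\end{proof}

Taking $\cY=0$, we see that $P \rightarrow X$ is a $G$-torsor outside a closed subset $\Sigma \subset X$ of codimension at least $3$. In particular $X \setminus \Sigma$ is smooth.

\subsection*{The local ring of invariants}
Fix a prime $p$ and a monodromy datum $(\cG,\cT,\cY,\nu)$ for $G$ at $p$. Over $\Q_p(\pi)$ the cocycle $\kappa$ is trivial, and we identify $G$ with $\cG$. Let $F/\Q_p$ be a finite unramified extension over which $\cY$ and the character group $\cT^\vee$ are constant. Write $\OO$ for its ring of integers, and put $\OO^\prime=\OO[\pi]$. These two rings have the same residue field.

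Let $W=\OO[\cG]^{\oplus r}$. As $\cT_\OO$ is diagonalizable,
\[
W=\bigoplus_{(\psi,y) \in \cT^\vee \times \cY} W_{\psi,y},
\]
where $W_{\psi,y}$ consists of the tuples of functions that are supported over $y$ and satisfy $f(x+t)=\psi(t)f(x)$ for $t \in \cT$. We call these summands \emph{blocks}. Since $\cG \rightarrow \cG/\cT$ is a $\cT$-torsor, each block is free of rank at least $r$. Define $a(\psi,y) \in \{0,\dotsc,n-1\}$ by
\[
\psi(\nu(y,\zeta))=\zeta^{a(\psi,y)} \qquad (\zeta \in \mu_n).
\]
Modulo $n$, this is bilinear in $\psi$ and $y$. For $f \in W_{\psi,y}$, formula \eqref{eqn:star} shows that $f^\prime=\pi^{a(\psi,y)} f$ satisfies $f^\prime(\sigma * x)=\sigma(f^\prime(x))$ for all $\sigma \in G_F$. Hence, inside $W \otimes F(\pi)$,
\begin{equation}\label{eqn:V}
V \otimes F=\bigoplus_{\psi,y} \pi^{a(\psi,y)} W_{\psi,y}[1/p].
\end{equation}

Choose a basis $w_0,\dotsc,w_m$ of $W$ with each $w_i$ in some block $W_{\psi_i,y_i}$. Let $\Lambda \subseteq \Z^{m+1}$ be the lattice of vectors $e$ with $\prod \psi_i^{e_i}=1$. Thus a monomial $w^e$ is $\cT$-invariant precisely when $e \in \Lambda$. For $z \in \cY$ put
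\[
a_z(e)=\sum_i e_i \, a(\psi_i,y_i+z), \qquad \alpha(e)=\max_{z \in \cY} a_z(e).
\]
The function $\alpha$ is convex and piecewise linear. It depends only on the total degree of $w^e$ in each block, and it is unchanged when the blocks are permuted by a translation of $\cY$. By bilinearity,
\begin{equation}\label{eqn:cong}
\alpha(e) \equiv a_0(e) \pmod{n} \qquad \text{for $e \in \Lambda$}.
\end{equation}
Define
\[
Q=\bigoplus_{e \in \Lambda,\; e \ge 0} \OO \cdot [e], \qquad \text{where $[e]=\pi^{\alpha(e)} w^e$}.
\]
By \eqref{eqn:V} and \eqref{eqn:cong}, this is a lattice in the $\cT$-invariant part of $\Sym V \otimes F$. Moreover
\begin{equation}\label{eqn:mult}
[e]\,[e^\prime]=p^{(\alpha(e)+\alpha(e^\prime)-\alpha(e+e^\prime))/n}\,[e+e^\prime],
\end{equation}
and the exponent of $p$ is a non-negative integer. So $Q$ is a graded $\OO$-algebra. The domains of linearity of $\alpha$ subdivide the positive orthant into rational polyhedral cones. Applying Gordan's lemma to each of them, we see that $Q$ is finitely generated. Only finitely many pairs $(\Lambda,\alpha)$ arise for a given $n$, so the degrees of the generators are bounded in terms of $n$.

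Translation by a point of $\cG$ permutes the blocks according to its image in $\cY$. It follows that $Q \otimes \OO^\prime$ is stable under $\cG_{\OO^\prime}$, which acts through $\cH=(\cG/\cT)_{\OO^\prime}$. The group $\Gal(F(\pi)/\Q_p(\pi))=\Gal(F/\Q_p)$ permutes the blocks and preserves $a$, so it too preserves $Q$. Let
\[
R_p=Q \cap \bigl((\Sym V)^G \otimes \Q_p\bigr).
\]
By unramified descent and flat base change, $R_p \otimes \OO^\prime=(Q \otimes \OO^\prime)^{\cH}$. Hence $R_p$ is a finitely generated $\Z_p$-algebra, $\Proj R_p$ is a flat model of $X_{\Q_p}$, and
\begin{equation}\label{eqn:quot}
(\Proj R_p)_{\OO^\prime}=(\Proj Q)_{\OO^\prime}/\cH.
\end{equation}

\subsection*{The toric special fibre}
Let $Z$ be the geometric special fibre of $\Proj Q$. By \eqref{eqn:mult}, the product $[e][e^\prime]$ modulo $p$ equals $[e+e^\prime]$ if $e$ and $e^\prime$ lie in a common cone of the subdivision, and is zero otherwise. So $Z$ is a reduced union of $m$-dimensional toric varieties, one for each maximal cone, and its torus orbits correspond to the non-zero cones.

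\begin{lem}\label{lem:toric}
The scheme $Z$ is nodal along every orbit of codimension at most $1$. It is smooth along these orbits if $\cY=0$.
\end{lem}
\begin{proof}
Let $\tau$ be the cone of the orbit, and invert $[e]$ for some $e$ in the relative interior of $\tau$. Let $\Lambda_0 \subset \Lambda$ consist of the vectors of total degree $0$. If $\tau$ is maximal, the resulting chart is the torus with character group $\Lambda_0$. If $\tau$ has codimension $1$ and lies in the boundary of the orthant, the chart is defined by a half-space of $\Lambda_0$, and is the product of $\Aff^1$ with a torus. Otherwise $\tau$ is a wall between two maximal cones. The coordinate ring then has a basis indexed by $\Lambda_0$. Basis elements on the wall are units, and two on opposite sides of it have product zero. So the chart is the product of $\{x_0x_1=0\}$ with a torus. This last case does not arise if $\cY=0$, for then $\alpha$ is linear.
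\end{proof}

\begin{lem}\label{lem:freeZ}
The group scheme $\cH$ acts freely on $Z$ outside a closed subset of codimension at least $2$.
\end{lem}
\begin{proof}
Let $U \subseteq (\Proj Q)_{\OO^\prime}$ be the union of the charts $[e] \ne 0$, where $w^e$ runs through the $\cT$-invariant monomials that involve every block. This is stable under $\cH$. If $w_i$ and $w_j$ lie in the same block and $e_j>0$, then $w_i/w_j$ is regular on the chart $[e] \ne 0$, since replacing a factor $w_j$ by $w_i$ does not change $\alpha$. Now $W_{1,y} \otimes \OO^\prime=\OO^\prime[\cH_y]^{\oplus r}$. We therefore obtain a morphism
\[
\beta \; \colon \; U \rightarrow \prod_{y \in \cY} \Proj \Sym (W_{1,y} \otimes \OO^\prime).
\]
It is $\cH$-equivariant, because it is so on the generic fibre and $U$ is flat. The geometric special fibre of the target is the variety $\Pi$ of Lemma~\ref{lem:free}.

Let $Z_\tau \subset Z$ be an orbit of codimension at most $1$. Its cone lies in at most one coordinate hyperplane. Every block has at least two variables, so $Z_\tau \subset U$. Moreover, at most one of the coordinates of $\Pi$ vanishes on $\beta(Z_\tau)$. As $\beta$ is a monomial map, it sends $Z_\tau$ onto a torus orbit of codimension at most $1$ in $\Pi$, with fibres of constant dimension. The stabilizer of a point of $Z_\tau$ is contained in that of its image. By Lemma~\ref{lem:free}, it is trivial outside a closed subset of codimension at least $2$ in $Z_\tau$. The remaining orbits have codimension at least $2$ in $Z$.
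\end{proof}

\subsection*{Passing to the quotient}

\begin{lem}\label{lem:quotient}
The special fibre of $\Proj R_p$ is nodal in codimension one. If $\cY=0$ then it is smooth in codimension one.
\end{lem}
\begin{proof}
On the open set where $\cH$ acts freely, the quotient map in \eqref{eqn:quot} is a torsor \cite[Expos\'e V, Th\'eor\`eme 4.1]{SGA3}, and its formation commutes with passage to the special fibre. The quotient map is finite and surjective. So by Lemma~\ref{lem:freeZ}, it suffices to consider the image of a point $x \in Z$ which has trivial stabilizer and lies in an orbit of codimension at most $1$. Let $\cH^0$ be the identity component of the special fibre of $\cH$. The map $Z/\cH^0 \rightarrow Z/\cH$ is \'etale at the image of $x$, and we may work with $Z/\cH^0$ instead.

If $Z$ is smooth at $x$ then so is the quotient, because regularity descends along faithfully flat maps. Otherwise, by Lemma~\ref{lem:toric}, near $x$ we have $Z=Z_1 \cup Z_2$, where the components $Z_1$, $Z_2$ are smooth and the scheme $Z_1 \cap Z_2$ is a smooth divisor in each. The ideal of $Z_i$ is spanned by those $[e]$ with $e$ outside the corresponding maximal cone. This condition depends only on the degrees of $w^e$ in the blocks, and $\cH^0$ preserves each block. Thus $Z_1$ and $Z_2$ are $\cH^0$-stable subschemes. By flat descent, $Z/\cH^0$ is locally the reduced union of two smooth components whose scheme-theoretic intersection is a smooth divisor in each. Such a union is nodal.
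\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
At each prime where $G$ is log flat we choose a datum, with $\cT=\cY=0$ if $G$ is finite flat there. For $p \mid n$ there are only finitely many $G_{\Q_p}$-modules of order $n$, and we make this choice once for each of them.

We claim that $R_p$ is generated in degrees at most $b$, where $b$ depends only on $n$. For $p \mid n$ this holds because only finitely many rings occur. For $p \nmid n$, the group $\cH$ becomes diagonalizable over an unramified extension. The algebra $Q$ is then generated by eigenvectors of bounded degree. Among any $n$ characters of $\cH$, some non-empty subfamily has trivial product. So the invariants are generated by products of at most $n$ of these eigenvectors, and the claim follows. Consequently, for $d_0=b \cdot b!$, the $d_0$-th Veronese subring of $R_p$ is generated by its piece $(R_p)_{d_0}$.

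For all but finitely many $p$, the datum comes from a single finite \'etale model of $G$ over a ring $\Z[1/D]$. Hence there is a lattice in $(\Sym^{d_0} V)^G$ whose completion is $(R_p)_{d_0}$ at every prime where $G$ is log flat. Use a basis of this lattice to embed $X$. Then $\cX_{\Z_p}=\Proj R_p$ at all such primes, and Lemma~\ref{lem:quotient} completes the proof.
\end{proof}

\section{A Bertini theorem for semistable curves}\label{sec:bertini}

Two known results are needed in this section. The first is a case of Poonen's Bertini theorem over finite fields.

\begin{thm}[Poonen, {\cite[Theorem 1.3]{Poonen}}]\label{thm:Poonen}
Let $Z_1,\dotsc,Z_u$ be disjoint smooth locally closed subschemes of $\PP^N_{\F_p}$. For every sufficiently large $d$, there is a hypersurface of degree $d$ over $\F_p$ that meets each $Z_i$ transversally (and so misses those of dimension $0$).
\end{thm}

The second is Ekedahl's sieve; see also \cite[Section 9.3]{PS}. Densities in $\Z^D$ are taken with respect to cubes centred at the origin.

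\begin{thm}[Ekedahl, {\cite{Ekedahl}}]\label{thm:Ekedahl}
Let $\cB \subset \Aff^D_\Z$ be a closed subscheme whose generic fibre has codimension at least $2$. For each prime $p$ let $\Omega_p \subseteq \F_p^D$ be non-empty, and suppose that $\Omega_p$ contains $\F_p^D \setminus \cB(\F_p)$ for all but finitely many $p$. Then the vectors in $\Z^D$ that reduce into $\Omega_p$ for every $p$ have positive density.
\end{thm}

Fix $m \ge 2$, and a finite list of pairs consisting of an integer $N$ and a polynomial of degree $m$. We call a closed subscheme of $\PP^N$ \emph{admissible} if it is flat over the base and its Hilbert polynomial appears, together with $N$, on the list. Admissible subschemes are parametrized by a scheme of finite type over $\Z$.

Let $Z$ be admissible over a field. We say that a tuple of forms $f=(f_1,\dotsc,f_{m-1})$ is \emph{good} for $Z$ if the subscheme of $Z$ on which they vanish is a nodal curve contained in the Cohen--Macaulay locus of $Z$. Theorem~\ref{thm:Poonen} provides good tuples for one prime at a time, with degrees that depend on the prime. The point of the next lemma is that one set of degrees serves for all primes.

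\subsection*{Good tuples over finite fields}

\begin{lem}\label{lem:finite}
Let $n \ge 1$ and let $S$ be a finite set of primes. There are arbitrarily large multiples $d_1 \le \dots \le d_{m-1}$ of $n$ with the following property. For every prime $p$, and every admissible $Z/\F_p$ that is nodal in codimension one, there is a good tuple over $\F_p$ of degrees $d_1,\dotsc,d_{m-1}$. If $p \in S$ and $Z$ is smooth in codimension one, the tuple can be chosen to define a smooth curve.
\end{lem}
\begin{proof}
Stratify $Z$ into its smooth locus, the locus of its singular nodal points, and smooth pieces of dimension at most $m-2$. A hypersurface transversal to all the strata meets $Z$ in a scheme that is again nodal in codimension one, and it lowers the dimension of every stratum. So $m-1$ successive transversal hypersurfaces form a good tuple. The resulting curve is smooth if $Z$ is smooth in codimension one.

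Consider the following conditions on $m+1$ linear forms over $\overline{\F}_p$:
\begin{enumerate}
\item[(1)] any $m-1$ of them form a good tuple for $Z$;
\item[(2)] any $m$ of them cut out a finite reduced subscheme of $Z$;
\item[(3)] they have no common zero on $Z$.
\end{enumerate}
By the classical Bertini theorem, these hold for general forms. The conditions are constructible in $Z$ and the forms jointly. By noetherian induction on the parameter scheme, there is an integer $\delta$, independent of $p$ and $Z$, with the following property: for each $Z$ there is a non-zero polynomial $\Phi$ over $\overline{\F}_p$ of degree at most $\delta$, in the coefficients of $m+1$ linear forms, whose non-vanishing implies (1)--(3). Increase $\delta$ so that it exceeds the primes in $S$. Choose $d_*$, as large as we wish, such that
\begin{equation}\label{eqn:dstar}
(md)^{m+1} \cdot \delta \cdot 2^{-d/(m+1)}<1 \qquad \text{for all $d \ge d_*$}.
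\end{equation}

There are only finitely many pairs $(p,Z)$ with $p \le \delta$. Applying Theorem~\ref{thm:Poonen} to all of them, $m-1$ times in succession, we find multiples $d_1 \le \dots \le d_{m-1}$ of $n$ with $d_1 \ge d_*$ that work for these pairs. We shall show that the same degrees work for $p>\delta$.

We take $f_i$ to be the product of the $d_i$ Frobenius conjugates of a linear form $l_i$ over $\F_{p^{d_i}}$. The factors are indexed by pairs $(i,a)$ with $a \in \Z/d_i\Z$. We choose $l_1,l_2,\dotsc$ in turn, subject to the following requirement at step $i$: whenever factors of $f_1,\dotsc,f_i$ with distinct indices are substituted for some of the $m+1$ arguments of $\Phi$, the resulting polynomial is non-zero.

There are at most $(md_i)^{m+1}$ such substitutions; fix one of them. First substitute only the factors of $f_1,\dotsc,f_{i-1}$, which gives a non-zero polynomial by induction. Then take a non-zero coefficient with respect to the arguments that are to remain free. We obtain a non-zero polynomial $\Psi$ of degree at most $\delta$, and it suffices that $\Psi$ should not vanish at a certain set of at most $m+1$ conjugates of $l_i$. After replacing $l_i$ by a conjugate, we may suppose that their indices $a$ satisfy $0 \le a \le d_i-d_i/(m+1)$. The value of $\Psi$ is then a polynomial in the coefficients of $l_i$ of degree at most $\delta p^{d_i-d_i/(m+1)}$. This polynomial is non-zero: as $p>\delta$, distinct monomials of $\Psi$ remain distinct, by the uniqueness of expansions in base $p$. Hence the proportion of forms $l_i$ over $\F_{p^{d_i}}$ at which it vanishes is at most $\delta p^{-d_i/(m+1)}$. By \eqref{eqn:dstar}, some $l_i$ satisfies the requirement for all substitutions.

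At the end of this process, any $m+1$ factors with distinct indices satisfy (1)--(3). Let $x$ be a common zero of the $f_i$ on $Z$. At least one factor of each $f_i$ vanishes at $x$, and by (3) at most $m$ factors vanish there. If exactly $m-1$ vanish, then (1) gives what we need at $x$. If $m$ vanish, then by (2) they generate the maximal ideal of the $m$-dimensional local ring of $Z$ at $x$. They are therefore local coordinates, and our curve is given by
\[
x_1=\dots=x_{m-2}=x_{m-1}x_m=0.
\]
This is a node, so the tuple is good.
\end{proof}

\subsection*{Good tuples over the integers}

\begin{prop}\label{prop:bertini}
Let $S$ and $d_1,\dotsc,d_{m-1} \ge 2$ be as in Lemma~\ref{lem:finite}. Let $\cX/\Z$ be admissible. Suppose its generic fibre $X$ is geometrically integral, and smooth outside a closed subset $\Sigma$ of codimension at least $3$. Then for a set of positive density of tuples $f$ of integral forms of degrees $d_1,\dotsc,d_{m-1}$, the subscheme $C_f=\{f=0\}$ of $X$ is a smooth curve disjoint from $\Sigma$, and:
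\begin{enumerate}
\item[(i)] $C_f$ has semistable reduction at $p$ whenever $\cX_{\F_p}$ is nodal in codimension one;
\item[(ii)] $C_f$ has good reduction at $p \in S$ whenever $\cX_{\F_p}$ is smooth in codimension one.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Aff^D_\Z$ be the space of tuples, and let $\cC \rightarrow \Aff^D_\Z$ be the universal intersection with $\cX$. Above a good tuple the $f_i$ form a regular sequence on the fibre of $\cX$, and so $\cC$ is flat there. The properties of being Cohen--Macaulay, and of being a nodal curve, are open in flat families. Since $\cC \rightarrow \Aff^D_\Z$ is proper, the tuples that are not good form a closed subset $\cB \subset \Aff^D_\Z$.

We check that $\cB_\Q$ has codimension at least $2$. The tuples with a zero on $\Sigma$ have codimension at least $(m-1)-(m-3)=2$. Now fix $x \in X \setminus \Sigma$. As $d_i \ge 2$, the $2$-jet of $f$ at $x$ can be prescribed arbitrarily. Vanishing at $x$ imposes $m-1$ conditions. For $C_f$ not to be a nodal curve at $x$, the Jacobian matrix must either have rank at most $m-3$, which imposes $6$ further conditions, or have rank $m-2$, which imposes $2$. In the latter case $C_f$ is locally cut out on a smooth surface by a function with a critical point at $x$. Its Hessian must be degenerate, and this is one more condition. We have at least $m+2$ conditions in all, while $x$ varies in dimension $m$.

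If $\cX_{\F_p}$ is nodal in codimension one, let $\Omega_p$ be the set of good tuples over $\F_p$; in case (ii), keep only those that define smooth curves. These sets are non-empty by Lemma~\ref{lem:finite}. For the finitely many other primes put $\Omega_p=\F_p^D$. By Theorem~\ref{thm:Ekedahl}, the tuples reducing into every $\Omega_p$ have positive density. For such a tuple, the fibre of $\cC$ is a proper flat model of $C_f$ over $\Z_p$ with the special fibre required in (i) or (ii). Finally, the tuples for which $C_f$ is singular or meets $\Sigma$ lie in a proper closed subset of $\Aff^D_\Q$, and so have density zero.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:uniform}}\label{sec:proof}

To control the Galois image at all primes simultaneously, we use the following version of Hilbert's Irreducibility Theorem.

\begin{thm}[Landesman, Swaminathan, Tao and Xu, {\cite[Theorem 1.1]{LSTX}}]\label{thm:LSTX}
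Let $A \rightarrow U$ be a principally polarized abelian scheme of relative dimension $g$, where $U$ is a dense open subset of $\Aff^D_\Q$. Suppose the image $H$ of $\pi_1(U)$ in $\GSp_{2g}(\hat{\Z})$ is open. Then for a set of $u \in \Z^D$ of density $1$, the adelic Galois image of $A_u$ is open and contains the commutator subgroup of $H$.
\end{thm}

In \cite{LSTX} the conclusion is expressed as an equality of indices: the image has index $[H \cap \Sp_{2g}(\hat{\Z}) : \overline{[H,H]}]$ in $H$. This gives the form stated here, since by the Kronecker--Weber theorem the image meets $\Sp_{2g}(\hat{\Z})$ in its own closed commutator subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $G$ be the group scheme over $\Q$ with $G(\Qb)=M^\vee$. It is log flat, or finite flat, wherever $M$ is. Let $P$ and $X$ be as in \eqref{eqn:X}, and let $\cX \subseteq \PP^N_\Z$ be given by Proposition~\ref{prop:model}. The integer $N$ and the Hilbert polynomial of $\cX$ depend only on $d_0$ and the abstract group $G(\Qb)$. They therefore belong to a finite list determined by $n$. Apply Lemma~\ref{lem:finite} to this list. The resulting degrees $d_1,\dotsc,d_{m-1}$ do not depend on $M$.

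Let $U \subset \Aff^D_\Q$ be the open set of tuples $f$ for which $C=C_f$ is a smooth curve disjoint from $\Sigma$. For $f \in U$, the inverse image $\widetilde{C} \subset P$ of $C$ is a smooth complete intersection of hypersurfaces of degrees $d_0d_1,\dotsc,d_0d_{m-1}$. In particular it is geometrically connected. As $\widetilde{C} \rightarrow C$ is \'etale of degree $n$, the genus $g$ of $C$ is determined by
\[
n(2g-2)=\Bigl(\sum_{i=1}^{m-1} d_0d_i-m-1\Bigr)\prod_{i=1}^{m-1} d_0d_i .
\]
So $g$ is independent of $M$, and can be made arbitrarily large. We take $g \ge n+2$. Pushing out the $G$-torsor $\widetilde{C} \rightarrow C$ by the characters of $G$ gives a Galois equivariant homomorphism
\[
M=\Hom(G,\mathbb{G}_m) \rightarrow \Pic^0(C_{\Qb})=J(\Qb).
\]
It is injective because $\widetilde{C}$ is geometrically connected. By Propositions~\ref{prop:model} and~\ref{prop:bertini}, part (a) holds for a set of integral $f$ of positive density.

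It remains to show that (b)--(d) hold for a set of $f$ of density $1$. Fix general complex forms $f_1,\dotsc,f_{m-2}$. They cut out a smooth projective surface $Y \subseteq X_{\mathbb{C}}$ disjoint from $\Sigma$. Its inverse image in $P$ is a smooth complete intersection surface, and so is simply connected. Thus $H_1(Y,\Z)=G(\mathbb{C})$. Now let $f_{m-1}$ vary in a Lefschetz pencil, and let $C$ be a smooth member. We use the following standard facts \cite{Lamotke}:
\begin{itemize}
\item $H_1(Y,\Z)$ is the quotient of $H_1(C,\Z)$ by the span of the vanishing cycles;
\item the monodromy group $\Gamma$ of the pencil is generated by the Picard--Lefschetz transvections along the vanishing cycles;
\item up to sign, the vanishing cycles form a single $\Gamma$-orbit.
\end{itemize}

Let $\ell$ be an odd prime. By the first fact, $M[\ell]$ is the image of $H^1(Y,\mu_\ell)$ in $J[\ell]=H^1(C,\mu_\ell)$, and $M[\ell]^\perp$ is spanned by the vanishing cycles. If $\ell \mid n$ then $\ell \mid d_{m-1}$, so the class of $C$ on $Y$ is zero modulo $\ell$. The cup product of any two classes of $H^1(Y,\mu_\ell)$ therefore vanishes on $C$, and $M[\ell]$ is totally isotropic. If $\ell \nmid n$ then $M[\ell]=0$. In either case $\mathcal{V}=M[\ell]^\perp/M[\ell]$ is a non-degenerate symplectic space of dimension at least $4$, spanned by vanishing cycles.

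A non-zero $\Gamma$-stable subspace of $\mathcal{V}$ pairs non-trivially with some vanishing cycle. It contains that cycle by the Picard--Lefschetz formula, and so contains them all. Thus $\Gamma$ acts irreducibly on $\mathcal{V}$. By McLaughlin's theorem \cite{McLaughlin}, an irreducible linear group over $\F_\ell$ generated by transvections is a full special linear or symplectic group when $\ell$ is odd. Hence $\Gamma$ maps onto $\Sp(\mathcal{V})$.

In particular, $\Gamma$ maps onto $\Sp_{2g}(\F_\ell)$ for all $\ell \nmid 2n$, and so is Zariski dense in $\Sp_{2g}$. By strong approximation \cite{MVW}, its closure in $\Sp_{2g}(\hat{\Z})$ is open. Therefore Theorem~\ref{thm:LSTX} applies to the family of Jacobians over $U$. For a set of $f$ of density $1$, the Galois image of $J$ is open and contains the commutator subgroup of $\Gamma$. This proves (b). The group $\Sp(\mathcal{V})$ is perfect and $\chi$ is surjective, which proves (c). Finally, the transvections along two vanishing cycles with non-zero pairing modulo $\ell$ generate a copy of $\SL_2(\F_\ell)$ in $\Sp(J[\ell])$. This group is perfect for $\ell \ge 5$, and (d) follows.
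\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is clear that (iv) implies (i), and that (i) implies (ii). Lemma~\ref{lem:necessary} shows that (ii) implies (iii). The Jacobian of a curve with semistable reduction is semistable \cite[Section 9.4]{BLR}, so (iii) implies (iv) by Theorem~\ref{thm:uniform}.
\end{proof}

\section{Proof of Corollaries~\ref{cor:modl},~\ref{cor:ladic} and~\ref{cor:exceptional}}

For Corollary~\ref{cor:modl}, let $M=\F_\ell^k$ with the action $\overline{\rho}$. This is finite flat at $\ell$, and log flat at all other primes by Lemma~\ref{lem:tame}. Apply Theorem~\ref{thm:uniform} with $n=\ell^k$ and $S=\{\ell\}$.

Next let $\rho$ be as in Corollary~\ref{cor:ladic}. By a theorem of Breuil and Kisin \cite[Corollary 2.2.6]{Kisin}, its restriction to $G_{\Q_\ell}$ is the Tate module of an $\ell$-divisible group over $\Z_\ell$. Its reduction modulo $\ell^t$ is therefore finite flat at $\ell$. This reduction is log flat at the other primes by Lemma~\ref{lem:tame}, and Theorem~\ref{thm:main} applies.

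Finally, for Corollary~\ref{cor:exceptional}, take $M=\prod_{\ell \in L} \Z/\ell\Z$ with the trivial action. This is finite flat everywhere, so the Jacobian $J$ given by Theorem~\ref{thm:uniform} is semistable. For $\ell \in L$, the subspace $M[\ell]$ is a Galois stable line in $J[\ell]$. For every other odd prime $\ell$ we have $M[\ell]=0$, and part (c) of the theorem says that $\overline{\rho}_{J,\ell}$ is surjective. \qed

\end{document}
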